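\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\Ped}{\operatorname{Ped}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\ol}{\overline}
\newcommand{\td}{\widetilde}
\newcommand{\au}{\approx_u}

\title{On classification of finite simple amenable $C^*$-algebras:\\
a short proof, including the stably projectionless case}
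\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Gong and Lin that finite separable simple
amenable $\cZ$-stable $C^*$-algebras in the UCT class are determined by the Elliott
invariant. One argument covers the unital and the stably projectionless cases, and it
uses no earlier classification theorem for simple $C^*$-algebras.
\end{abstract}

\section{Introduction}

The purpose of this paper is to give a short proof of the isomorphism theorem for finite
separable simple $C^*$-algebras of finite nuclear dimension in the UCT class.

A non-elementary separable simple $C^*$-algebra $A$ of finite nuclear dimension is nuclear
and absorbs the Jiang--Su algebra $\cZ$ (\cite{W}, \cite{Ti}). It belongs to one of three cases.

Case 1: $A$ is purely infinite.

Case 2: $A$ is finite and $A\otimes\cK$ contains a non-zero projection.

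Case 3: $A$ is stably projectionless.

\noindent
Under the UCT, the first case was classified by Kirchberg and Phillips (see \cite{Rbk}) and
the second in \cite{GLN}, \cite{EGLN} and \cite{TWW}. Gong and Lin \cite{GL} completed the
third, building on \cite{EGLN1}, \cite{EGLN2}, \cite{GL2} and \cite{GL3}. Together with the
second case this gave their main theorem (Theorem 14.9 of \cite{GL}): the Elliott invariant is
complete for all the finite algebras. Their proof goes through inductive limit models,
tracial approximation, determinants, homotopy lemmas, rotation maps and Winter's deformation
technique.

In the unital case there is a second approach. It began with Schafhauser (\cite{S1},
\cite{S2}) and was carried out in general by Carri\'on, Gabe, Schafhauser, Tikuisis and White
\cite{CGSTW}. One classifies maps into a tracial sequence algebra by traces, and then
classifies their lifts to the norm sequence algebra by $KK$-theory. Schafhauser \cite{S3}
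observed that an embedding which is invertible on $KK$-theory and on traces can be inverted,
up to approximate unitary equivalence, without computing the obstruction group. Gardella
\cite{Gar}, in a recent classification of group actions on unital algebras, produces such an
embedding from a lift whose $KK$-class is prescribed in the preimage of a limit of tracial
completions. This avoids the total invariant of \cite{CGSTW}. A non-unital sequel to
\cite{CGSTW}, based on a non-unital total invariant, has been announced (see the introduction
of \cite{GM}). We know of no complete proof of Case 3 in the literature other than that of \cite{GL}.

We prove the whole of Theorem 14.9 of \cite{GL}, and we show that each isomorphism of
invariants is induced by an isomorphism of algebras (see Theorem \ref{Tmain}). The outline is
that of the second approach, in the form it takes in \cite{S3} and \cite{Gar}, and the credit for it
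belongs there. Two observations extend it to Case 3 and shorten it even in Case 2.

First, it helps to have no unit. In both cases we pass to a \emph{non-unital} hereditary
subalgebra with compact tracial state space. An extension with non-unital nuclear quotient is
absorbing as soon as it is purely large, and we read this off from strict comparison. So there
is no de-unitization, no condition on the class of the unit in the lifting theorem, and no use of the corona
factorization property.

Second, the stable uniqueness theorem of Dadarlat and Eilers is already enough. Its stabilizing
summand is removed in \cite{CGSTW} by tensoring with $\cZ$, and in general by Szab\'o \cite{Sz},
who proves that Paschke dual algebras are $K_1$-injective. We remove it with one explicit
sequence of unitaries, which absorbs the summand into both maps at once (Lemma \ref{Luniq}).
We have not seen this argument elsewhere.

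The results that we quote are published and are stated in Section 2. Apart from general
$KK$-theory and extension theory, they are the basic regularity properties of $\cZ$-stable
algebras and the classification by traces of maps into tracial sequence algebras \cite{CETW}.
The last is a uniform version of a consequence of Connes' theorem and involves no $K$-theory.
We do not use the unital classification theorem, the quasidiagonality theorem of \cite{TWW}, or
any result of \cite{GL}, \cite{CGSTW}, \cite{S3}, \cite{Sz} or \cite{Gar}.

The sections are arranged as follows. Section 2 contains the preliminaries. Section 3 obtains
absorbing extensions from comparison, and Section 4 uses them to classify lifts. Section 5
deals with reindexing and with the $K$-theory of the tracial completion. Section 6 contains the
existence theorem. In Section 7 we prove the isomorphism theorem.

\section{Preliminaries}

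\begin{df}
Homomorphisms are $*$-homomorphisms. For a $C^*$-algebra $D$, we write $\td D$ for $D$ with a
unit adjoined and $M(D)$ for the multiplier algebra. For $a,b\in D_+$ put
$\Her(a)=\ol{aDa}$, and write $a\lesssim b$ if $w_n^*bw_n\to a$ for some $w_n\in D$.
Recall that $\|a-b\|<\delta$ implies $(a-\delta)_+\lesssim b$.
For homomorphisms $\phi,\psi:A\to D$ with $A$ separable, $\phi\au\psi$ means that
$u_n\phi(a)u_n^*\to\psi(a)$ for all $a\in A$, for some unitaries $u_n\in\td D$.

We use Elliott's intertwining in the following form (Corollary 2.3.4 of \cite{Rbk}). If $A$ and $B$
are separable and $\phi:A\to B$, $\psi:B\to A$ satisfy $\psi\phi\au\id_A$ and
$\phi\psi\au\id_B$, then there is an isomorphism $\phi':A\to B$ with $\phi'\au\phi$.
\end{df}

\begin{df}\label{DEll}
Let $A$ be separable and simple, with a strictly positive element $e_A$. Let $T(A)$ be the
set of tracial states. Let $\td T(A)$ be the cone of densely defined lower semicontinuous traces,
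with the topology of pointwise convergence on the Pedersen ideal $\Ped(A)$. Non-zero traces
are faithful. Put $d_\tau(a)=\lim_n\tau(a^{1/n})$ for $a\in(A\otimes\cK)_+$, and
$\Sigma_A(\tau)=d_\tau(e_A)=\|\tau\|\in[0,\infty]$. The pairing with $K_0(A)$ is given by
$\rho_A([p]-[p'])(\tau)=\tau(p-p')$, where $p,p'$ are projections in matrices over
$\Ped(A)+\C1$ with the same scalar part. Let $\Sigma(K_0(A))$ be the set of classes of
projections in $A$. The Elliott invariant is
\[
\Ell(A)=\big((K_0(A),\Sigma(K_0(A)),\td T(A),\Sigma_A,\rho_A),K_1(A)\big).
\]
A graded homomorphism $\alpha:K_*(A)\to K_*(B)$ and a continuous affine map $\gamma$, from
$\td T(B)$ to $\td T(A)$ or from $T(B)$ to $T(A)$, are \emph{compatible} if
$\rho_B(\alpha(g))(\tau)=\rho_A(g)(\gamma(\tau))$ for all $g\in K_0(A)$ and all $\tau$.
An isomorphism $\Ell(A)\to\Ell(B)$ is a compatible pair in which $\alpha$ is bijective,
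$\gamma$ is a linear homeomorphism of cones, $\alpha(\Sigma(K_0(A)))=\Sigma(K_0(B))$ and
$\Sigma_A\circ\gamma=\Sigma_B$.

A non-zero hereditary subalgebra $\Her(a)$ of $A\otimes\cK$ is stably isomorphic to $A$
\cite{Br}. The inclusion identifies its $K$-groups, its cone of traces and its pairing with
those of $A$, and $\|\tau|_{\Her(a)}\|=d_\tau(a)$.
\end{df}

\begin{thm}[\cite{W}, \cite{Ti}; Sections 2 and 3 of \cite{TW}]\label{TZ}
A non-elementary separable simple $C^*$-algebra of finite nuclear dimension is nuclear and
$\cZ$-stable. If $B$ is separable and $\cZ$-stable, then so is each hereditary subalgebra of
$B\otimes\cK$, and $b\mapsto b\otimes1$ is approximately unitarily equivalent, by multiplier
unitaries, to an isomorphism $B\to B\otimes\cZ$.
\end{thm}

\begin{thm}\label{Treg}
Let $A$ be a finite separable simple nuclear $\cZ$-stable $C^*$-algebra, and let
$a,b\in(A\otimes\cK)_+$.
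\begin{enumerate}
\item[(1)] $A$ has stable rank one and $\td T(A)\neq\{0\}$. For each non-zero $c\in\Ped(A)_+$,
the set $\{\tau:\tau(c)=1\}$ is a compact base of $\td T(A)$.
\item[(2)] If $d_\tau(a)<d_\tau(b)$ for all non-zero $\tau\in\td T(A)$, then $a\lesssim b$.
\item[(3)] If neither $a$ nor $b$ is Cuntz equivalent to a projection, and
$d_\tau(a)=d_\tau(b)$ for all $\tau$, then $a$ and $b$ are Cuntz equivalent. Each continuous
linear function $\td T(A)\to[0,\infty)$ which vanishes only at $0$ has the form
$\tau\mapsto d_\tau(a')$, where $a'\in(A\otimes\cK)_+$ is not Cuntz equivalent to a projection.
\item[(4)] If $a\lesssim b$, there is $x\in A\otimes\cK$ with $x^*x=a$ and $xx^*\in\Her(b)$.
If also $b\lesssim a$, one can arrange that $\Her(xx^*)=\Her(b)$.
\end{enumerate}
\end{thm}

For (1) see \cite{R}, Corollary 6.8 of \cite{FLL}, and \cite{TT}. For (2) and (3) see \cite{R}
and Theorem 6.6 and Corollary 6.8 of \cite{ERS}. Part (4) is Theorem 3 of \cite{CEI}.

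In (4), let $x=v|x|$ be the polar decomposition. Then $\Ad v$ is an isomorphism
$\Her(a)\to\Her(xx^*)$. As a map into $A\otimes\cK$ it agrees with the inclusion on traces. It also
agrees with it on $K$-theory, since conjugation by the columns $(\cos t,\,v\sin t)^T$ is a homotopy
between the two maps in $M_2(A\otimes\cK)$.

\begin{df}
Let $\cS$ be the class of \emph{non-unital} separable simple nuclear $\cZ$-stable
$C^*$-algebras $B$ such that all traces in $\td T(B)$ are bounded and $T(B)$ is non-empty and
compact. These algebras are finite and may contain projections. The class is closed under
taking matrix algebras.
\end{df}

\begin{df}\label{Dseq}
Let $B\in\cS$ and put $\|b\|_2=\sup_{\tau\in T(B)}\tau(b^*b)^{1/2}$. Let
$B_\infty=\ell^\infty(B)/c_0(B)$, and let $\iota:B\to B_\infty$ be the constant embedding. The
sequences with $\|b_n\|_2\to0$ give an ideal $J_B$ and an extension
\[
0\to J_B\to B_\infty\stackrel{q}{\to}B^\infty\to0 .
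\]
By Dini's theorem, an increasing approximate unit of $B$ represents a unit of $B^\infty$. Since
$B_\infty$ has no unit, $J_B\ne0$.

The \emph{tracial completion} $\ol B\subset B^\infty$ (see \cite{Oz}) consists of the classes of
bounded $\|\cdot\|_2$-Cauchy sequences. It is a unital $C^*$-subalgebra which contains
$B\cong q\iota(B)$. The traces in $T(B)$ and the norm $\|\cdot\|_2$ extend to $\ol B$ by continuity.
The unit ball of $\ol B$ is the $\|\cdot\|_2$-completion of that of $B$. So elements of $B^\infty$
may also be represented by bounded sequences in $\ol B$, and $\ol B$ then corresponds to the
constant sequences. Put $E_B=q^{-1}(\ol B)$. Thus $\iota(B)\subset E_B\subset B_\infty$.

A \emph{reindexing} is a map $r:\N\to\N$ with $r(n)\ge n$ for all $n$. It defines
endomorphisms $r^*:(b_n)\mapsto(b_{r(n)})$ of $B_\infty$, $J_B$, $E_B$ and $B^\infty$. These
fix $\iota(B)$ and $\ol B$ pointwise.

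Let $A\in\cS$ and let $\gamma:T(B)\to T(A)$ be continuous and affine. A homomorphism $\theta$ from
$A$ to $B^\infty$ or to $B_\infty$ \emph{induces} $\gamma$ if
\[
\lim_{n\to\infty}\ \sup_{\tau\in T(B)}|\tau(b_n)-\gamma(\tau)(a)|=0
\]
whenever $a\in A$ and $(b_n)$ represents $\theta(a)$. Reindexing and unitary conjugation
preserve this property. For maps into $B$ or $\ol B$ it says that $\tau\circ\theta=\gamma(\tau)$
for all $\tau\in T(B)$.
\end{df}

\begin{thm}[\cite{CETW}]\label{Ttr}
Let $A,B\in\cS$.
\begin{enumerate}
\item[(1)] Each continuous affine map $\gamma:T(B)\to T(A)$ is induced by a homomorphism
$A\to B^\infty$, which is unique up to conjugation by a unitary of $B^\infty$.
\item[(2)] Projections $p,p'\in\ol B$ with $\tau(p)=\tau(p')$ for all $\tau\in T(B)$ are
unitarily equivalent in $B^\infty$.
\item[(3)] If $X\subset B^\infty$ is separable and self-adjoint, each unitary in
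$B^\infty\cap X'$ equals $e^{ih}$ for some self-adjoint $h\in B^\infty\cap X'$.
\end{enumerate}
\end{thm}

These are Theorem A, Theorem 2.2 (with domain $\C$) and Proposition 2.1 of \cite{CETW}. The
hypothesis CPoU of the last two holds by Theorem I of \cite{CETWW}. The first two are stated
in \cite{CETW} in terms of $T(B^\infty)$, and the translation is as follows. A limit trace is a trace
$\sigma((b_n))=\lim_{n\to\omega}\tau_n(b_n)$, with $\tau_n\in T(B)$ and $\omega$ a free
ultrafilter. On $\ol B$ it agrees with $\lim_\omega\tau_n\in T(B)$. The limit traces have dense
convex hull in $T(B^\infty)$ (Proposition 2.5 of \cite{CETW}). Hence each $\sigma\in T(B^\infty)$
agrees on $\ol B$ with $\sigma|_B\in T(B)$, and $\theta$ induces $\gamma$ if and only if
$\sigma\circ\theta=\gamma(\sigma|_B)$ for all $\sigma\in T(B^\infty)$.

\begin{NN}\label{NKK}
We recall some $KK$-theory (see \cite{Bl}, \cite{JT} and \cite{Sk}). Let $A$ be separable and
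nuclear. For any $C^*$-algebra $D$, let $KK^*(A,D)$ be the direct limit of the groups
$KK^*(A,D_0)$ over the separable $C^*$-subalgebras $D_0\subset D$. Since $A$ is nuclear and direct
limits are exact, each ideal $J\subset E$ gives a natural six-term exact sequence, which contains
\[
KK(A,J)\to KK(A,E)\to KK(A,E/J)\stackrel{\partial}{\to}KK^1(A,J).
\]
The first map is injective if the extension splits. If $E$ is separable and $E/J=A$, then
$\partial[\id_A]$ is the class of the extension in $KK^1(A,J)\cong{\rm Ext}(A,J)$.

A \emph{Cuntz pair} is a pair of homomorphisms $\phi,\psi:A\to E$ which agree modulo $J$. It has
a class $[\phi,\psi]\in KK(A,J)$, whose image in $KK(A,E)$ is $[\phi]-[\psi]$. This class is
natural in $A$ and in $(E,J)$, and additive under direct sums. It is unchanged by homotopy and by
conjugating both maps with the same unitary. Also $[\phi,\psi]+[\psi,\chi]=[\phi,\chi]$. If $I$
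is separable and stable, each element of $KK(A,I)$ is the class of a Cuntz pair with values in $M(I)$.

Suppose that $A$ satisfies the UCT \cite{RS} and that $D$ is separable. Then the map
$KK(A,D)\to{\rm Hom}(K_*(A),K_*(D))$ is surjective, and it is injective if $K_*(D)$ is divisible.
If $D$ also satisfies the UCT, an element which is bijective on $K$-theory is a $KK$-equivalence.
\end{NN}

\begin{thm}[Theorem 3.8 of \cite{DE}; see also \cite{Lin}]\label{TDE}
Let $A$ and $I$ be separable, with $I$ stable. Let $\phi,\psi:A\to M(I)$ be a Cuntz pair with
$[\phi,\psi]=0$ in $KK(A,I)$. Then there are a homomorphism $\sigma:A\to M(I)$ and unitaries
$u_n\in M_2(I)+\C1$ such that
\[
\|u_n(\phi(a)\oplus\sigma(a))u_n^*-\psi(a)\oplus\sigma(a)\|\to0\quad\text{for all }a\in A.
\]
\end{thm}

\begin{df}
Let $I$ be separable and stable. A \emph{unitary row} is a pair $U=(U_1,U_2)$ of isometries in
$M(I)$ with $U_1U_1^*+U_2U_2^*=1$, that is, a unitary from the Hilbert module $I\oplus I$ to $I$.
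An extension of $A$ by $I$, or its Busby map $\beta:A\to M(I)/I$, is \emph{absorbing} if for each
homomorphism $\sigma:A\to M(I)$ there is a unitary row $U$ with
$U(\beta\oplus\sigma)U^*=\beta$ modulo $I$.
\end{df}

\begin{thm}\label{TEK}
{\rm (1) (Theorem 2.1 and Proposition 2.2 of \cite{HR})} A separable $C^*$-algebra $D$ is
stable if, for all $a\in D_+$ and $\ep>0$, there is $z\in D$ with $\|z^*z-a\|<\ep$ and
$\|(z^*z)(zz^*)\|<\ep$.

{\rm (2) (\cite{EK}, in the form of Theorem 2.1 of \cite{Ga1})} Let $0\to I\to E\to A\to0$ be an
extension of separable $C^*$-algebras, with $I$ stable and $A$ nuclear and non-unital. Suppose
that it is purely large, that is, for each $c\in E\setminus I$ the algebra $\ol{cIc^*}$ contains a
stable $C^*$-subalgebra which is full in $I$. Then the extension is absorbing.
\end{thm}

\section{Comparison}

Condition \eqref{eL} below is a known way to express pure largeness (cf.\ \cite{BG}). It also
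gives the stability of the ideal.

\begin{lem}\label{Labs}
Let $0\to I\to E\to A\to0$ be an extension of non-zero separable $C^*$-algebras, with $A$ nuclear
and non-unital. Suppose that
\begin{equation}\label{eL}
y\lesssim x\ \text{ in }E\qquad\text{for all }y\in I_+\text{ and }x\in E_+\setminus I.
\end{equation}
Then $I$ is stable and essential in $E$, and the extension is absorbing.
\end{lem}

\begin{proof}
Fix $x\in E_+\setminus I$ and put $D=\ol{xIx}=I\cap\Her(x)$. By \eqref{eL}, the ideal generated
by $x$ contains $I$. Hence $D$ is full in $I$. In particular $xI\neq0$, so $I$ is essential.

We show that $D$ is stable. Let $a\in D_+$ and $\ep>0$. Choose a positive $e\in C^*(a)$ with
$e(a-\ep)_+=(a-\ep)_+$, and put $x'=(1-e)x(1-e)$. Then $x'\in\Her(x)\setminus I$ and
$(a-\ep)_+x'=0$. Since $a^{1/2}\lesssim x'$, there is $w\in E$ such that
$z=(x')^{1/2}wa^{1/4}$ satisfies $\|z^*z-a\|<\ep$. We have $z\in D$ and $(a-\ep)_+z=0$. Thus
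$\|(z^*z)(zz^*)\|\le2\ep(\|a\|+\ep)$, and $D$ is stable by Theorem \ref{TEK}(1).

Taking $x$ strictly positive shows that $I$ is stable. Taking $x=cc^*$, for $c\in E\setminus I$,
gives $D=\ol{cIc^*}$. So Theorem \ref{TEK}(2) applies.
\end{proof}

\begin{lem}\label{Lmodel}
Let $A,B\in\cS$ and let $\theta:A\to B^\infty$ be a homomorphism which induces some
$\gamma:T(B)\to T(A)$. Then each separable subset of $q^{-1}(\theta(A))$ is contained in a
separable $C^*$-subalgebra $E$ with $q(E)=\theta(A)\cong A$ such that $I=E\cap J_B$ is stable and
essential in $E$ and $0\to I\to E\to A\to0$ is absorbing.
\end{lem}

\begin{proof}
Let $x\in q^{-1}(\theta(A))\setminus J_B$ and $y\in J_B$ be positive. We claim that $y$ is a limit
of elements $w^*xw$ with $w\in J_B$. We may assume that $x$ and $y$ are represented by positive
contractions $x_n$ and $y_n$. Write $q(x)=\theta(a)$ with $a\in A_+\setminus\{0\}$. As $A$ is
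simple and $T(B)$ is compact, $\delta=\frac13\min_\tau\gamma(\tau)(a)>0$. Let $\ep>0$. For all
large $n$ and all $\tau\in T(B)$,
\[
d_\tau((y_n-\ep)_+)\le\tau(y_n)/\ep<\delta<\tau(x_n)-\delta\le d_\tau((x_n-\delta)_+).
\]
By Theorem \ref{Treg}(2) there are $c_n\in B$ with $\|c_n^*(x_n-\delta)_+c_n-y_n\|<2\ep$ for
large $n$. Put $w_n=g(x_n)c_n$, where $g(t)=((t-\delta)_+/t)^{1/2}$. Then
\[
w_n^*x_nw_n=c_n^*(x_n-\delta)_+c_n\qquad\text{and}\qquad\|w_n\|^2\le(1+2\ep)/\delta .
\]
So $w=(w_n)\in B_\infty$ satisfies $\|w^*xw-y\|\le2\ep$. Multiplying $w$ on the right by an
approximate unit of $J_B$ proves the claim.

Choose a separable $C^*$-subalgebra $E_1$ with $q(E_1)=\theta(A)$ which contains the given set
and a non-zero element of $J_B$. Given $E_k$, choose countable dense sets $X_k\subset(E_k)_+$ and
$Y_k\subset(E_k\cap J_B)_+$ containing those chosen earlier. By the claim, we can adjoin countably
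many elements of $J_B$ to $E_k$ and obtain $E_{k+1}$ in which $y\lesssim(x-\delta)_+$ whenever
$y\in Y_k$, $x\in X_k$, $\delta>0$ is rational and $(x-\delta)_+\notin J_B$.

Let $E$ be the closure of $\bigcup_kE_k$ and put $I=E\cap J_B$. Then $\bigcup_kY_k$ is dense in
$I_+$. Given $x\in E_+\setminus I$, choose a rational $\delta$ with $0<\delta<\|q(x)\|/2$, and
$x'\in\bigcup_kX_k$ with $\|x-x'\|<\delta$. Then $(x'-\delta)_+\notin J_B$, so
$y\lesssim(x'-\delta)_+\lesssim x$ for all $y\in\bigcup_kY_k$. This gives \eqref{eL}, and
Lemma \ref{Labs} applies.
\end{proof}

\section{Stable uniqueness and $KK$-lifting}

The next lemma is the approximate form of Theorem A of \cite{Sz}. We deduce it directly from
Theorem \ref{TDE}. Unitaries like the $W_n$ below are familiar from proofs of Voiculescu's
theorem. The point is that the same $W_n$ serve for $\phi$ and for $\psi$.

\begin{lem}\label{Luniq}
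Let $A$ and $I$ be separable, with $I$ stable. Let $\phi,\psi:A\to M(I)$ be a Cuntz pair whose
common Busby map is absorbing. If $[\phi,\psi]=0$ in $KK(A,I)$, then there are unitaries
$v_n\in I+\C1$ such that $v_n\phi(a)v_n^*\to\psi(a)$ for all $a\in A$.
\end{lem}

\begin{proof}
Let $\sigma$ and $u_n$ be given by Theorem \ref{TDE}. We may replace $\sigma$ by its infinite
repeat, extending each $u_n$ by its scalar part. Then the commutant of $\sigma(A)$ contains
isometries $s_1,s_2,\dots$ with $\sum_ns_ns_n^*=1$ strictly, and also a unitary row $(t_1,t_2)$.

The second entry of a unitary row given by absorption is an isometry $V\in M(I)$ with
$\phi(a)V-V\sigma(a)\in I$ for all $a\in A$. Since $\phi(a)-\psi(a)\in I$, also
$\psi(a)V-V\sigma(a)\in I$. Put $V_n=Vs_n$. We have $\|ys_n\|\to0$ for each $y\in I$. So, for both
$\chi=\phi$ and $\chi=\psi$,
\begin{equation}\label{eV}
\chi(a)V_n-V_n\sigma(a)=(\chi(a)V-V\sigma(a))s_n\to0\quad\text{for all }a\in A.
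\end{equation}
Define
\[
W_n=\big(1-V_nV_n^*+V_nt_1V_n^*,\ \ V_nt_2\big).
\]
Both entries are isometries, and their range projections add up to $1$. So $W_n$ is a unitary row.
By \eqref{eV} and its adjoint, the first entry asymptotically commutes with $\chi(a)$, and the
second asymptotically intertwines $\sigma(a)$ with $\chi(a)$. Hence
\[
\|W_n(\chi(a)\oplus\sigma(a))W_n^*-\chi(a)\|\to0\quad\text{for }\chi=\phi,\psi\text{ and all }a\in A.
\]
The unitaries $v_n=W_nu_nW_n^*$ lie in $I+\C1$ and have the required property.
\end{proof}

The following is a non-unital version of the classification of lifts in \cite{S2} and \cite{CGSTW}.
A \emph{lift} of $\theta:A\to B^\infty$ is a homomorphism $\phi:A\to B_\infty$ with $q\phi=\theta$.

\begin{thm}\label{Tlift}
Let $A,B\in\cS$ and let $\theta:A\to B^\infty$ be a homomorphism which induces some
$\gamma:T(B)\to T(A)$.
\begin{enumerate}
\item[(1)] If $\phi$ and $\psi$ are lifts of $\theta$ and $[\phi,\psi]=0$ in $KK(A,J_B)$, then
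$\phi\au\psi$.
\item[(2)] If $\psi$ is a lift of $\theta$ and $\lambda\in KK(A,J_B)$, then there is a lift $\phi$
with $[\phi,\psi]=\lambda$.
\item[(3)] Suppose that $\theta(A)\subset\ol B$ and that $\xi\in KK(A,E_B)$ satisfies
$q_*\xi=[\theta]$ in $KK(A,\ol B)$. Then there is a lift $\phi:A\to E_B$ with $[\phi]=\xi$ in $KK(A,E_B)$.
\end{enumerate}
\end{thm}

\begin{proof}
In each part, $I\subset E\subset M(I)$ is given by Lemma \ref{Lmodel}. We may take $E$ large
enough to contain the ranges of the given lifts and any given separable subset of $J_B$.

(1) Take $E$ so large that $[\phi,\psi]=0$ in $KK(A,I)$, and apply Lemma \ref{Luniq}.

(2) Take $E$ so large that $\lambda$ comes from a Cuntz pair $\chi_1,\chi_0:A\to M(I)$. Let
$\sigma$ be the infinite repeat of $\chi_0$. By absorption there is a unitary row $U$ such that
$\psi'=U(\psi\oplus\sigma)U^*$ agrees with $\psi$ modulo $I$. As $\sigma\oplus\chi_0$ is unitarily
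equivalent to $\sigma$, there is a unitary row $W$ with $W(\psi'\oplus\chi_0)W^*=\psi'$. Put
$\phi=W(\psi\oplus\chi_1)W^*$. It agrees with $\psi$ modulo $I$, so it maps into $E$ and lifts
$\theta$. Moreover
\[
[\phi,\psi]=[\phi,\psi']+[\psi',\psi]=[\psi,\psi']+[\chi_1,\chi_0]+[\psi',\psi]=\lambda .
\]

(3) We use the exact sequence of $J_B\subset E_B$. By naturality, the class of
$0\to I\to E\to A\to0$ in $KK^1(A,I)$ has image $\partial[\theta]=\partial q_*\xi=0$ in
$KK^1(A,J_B)$. So this class is zero once $E$ is large enough. This means that the sum of the
extension with some split extension is split. Being absorbing, the extension itself splits, and we
obtain a lift $\psi:A\to E_B$. Since $q_*(\xi-[\psi])=0$, the element $\xi-[\psi]$ is the image of
some $\lambda\in KK(A,J_B)$. The lift $\phi$ given by (2) satisfies $[\phi]-[\psi]=\xi-[\psi]$.
\end{proof}

\section{Reindexing and the tracial completion}

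Lemmas \ref{Lorbit} and \ref{Ldesc} are a form of intertwining through reparametrizations
(cf.\ Theorem 4.3 of \cite{Ga2}), an idea that goes back to Kirchberg and Phillips.

\begin{lem}\label{Lorbit}
Let a group $G$ act by isometries on a metric space $(X,d)$, and let $(x_n)$ be a sequence in $X$.
Suppose that $\inf_{g\in G}d(gx_{r(n)},x_n)\to0$ for every reindexing $r$. Then there are a
reindexing $s$ and $g_n\in G$ such that $(g_nx_{s(n)})$ is a Cauchy sequence.
\end{lem}

\begin{proof}
The hypothesis says that $(x_n)$ is Cauchy for the pseudometric $d'(x,y)=\inf_gd(gx,y)$. Choose a
strictly increasing $s$ with $d'(x_{s(n+1)},x_{s(n)})<2^{-n}$. Then choose $g_n$ inductively with
$d(g_{n+1}x_{s(n+1)},g_nx_{s(n)})<2^{-n}$.
\end{proof}

\begin{lem}\label{Ldesc}
Let $A,B\in\cS$.
\begin{enumerate}
\item[(1)] Let $\Phi:A\to B_\infty$ be a homomorphism with $r^*\Phi\au\Phi$ for every reindexing
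$r$. Then there are a homomorphism $\phi:A\to B$, a reindexing $s$ and a unitary
$u\in\ell^\infty(\td B)$ such that $\iota\phi=\Ad u\circ s^*\Phi$.
\item[(2)] Each continuous affine map $\gamma:T(B)\to T(A)$ is induced by a homomorphism $A\to\ol B$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $(a_k)$ be dense in the unit ball of $A$, and represent $\Phi(a_k)$ by contractions
$(x_{n,k})_n$. Let $X$ be the set of sequences in the unit ball of $B$, with the metric
$d(x,y)=\sum_k2^{-k}\|x_k-y_k\|$. The unitary group of $\td B$ acts on $X$ by conjugation.
Unitaries in the unitization of $B_\infty$ lift to sequences of unitaries in $\td B$. So the points
$x_n=(x_{n,k})_k$ satisfy the hypothesis of Lemma \ref{Lorbit}. We obtain $s$ and $u=(u_n)$ such that
$(u_nx_{s(n),k}u_n^*)_n$ is Cauchy for each $k$. Thus $\Ad u\circ s^*\Phi$ maps each $a_k$, and hence
all of $A$, into $\iota(B)$.

(2) By Theorem \ref{Ttr}(1), some $\Theta:A\to B^\infty$ induces $\gamma$, and each $r^*\Theta$ is
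unitarily equivalent to $\Theta$. By Theorem \ref{Ttr}(3), the implementing unitary comes from a
sequence of unitaries $e^{ih_n}\in\td B$. The proof of (1), with $\|\cdot\|_2$ in the definition of
$d$, gives $s$ and $u$ such that $\Ad u\circ s^*\Theta$ maps $A$ into $\ol B$. This map still induces $\gamma$.
\end{proof}

The rest of this section proves what we need about the $K$-theory of $\ol B$. For the next lemma,
compare the classification of projections in \cite{CCEGSTW}. Extra copies of $\cZ$ are used for the
same purpose as here, in the unital case, in Proposition 4.6 of \cite{Gar}.

\begin{lem}\label{LK0}
Let $B\in\cS$. An element of $K_0(\ol B)$ which vanishes on all $\tau\in T(B)$ is zero.
\end{lem}

\begin{proof}
Replacing $B$ by a matrix algebra, we may write the element as $[p]-[p']$ with $p,p'\in\ol B$. By
Theorem \ref{Ttr}(2) there is $v\in B^\infty$, represented by contractions $v_n$, with $v^*v=p$ and
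$vv^*=p'$. Let $r$ be a reindexing. Since $r^*$ fixes $p$ and $p'$, the element
$w=r^*(v)^*v+1-p$ is a unitary which commutes with $p$, and $r^*(v)w=v$. By Theorem \ref{Ttr}(3),
$w=e^{ih}$ for a self-adjoint $h$ which commutes with $p$. Represent $h$ by self-adjoint
$h_n\in\ol B$. Replacing $h_n$ by $ph_np+(1-p)h_n(1-p)$, we may assume that $h_n$ commutes with $p$.
Then $\|v_{r(n)}e^{ih_n}-v_n\|_2\to0$.

Apply Lemma \ref{Lorbit} to the unit ball of $\ol B$ with the metric $\|\cdot\|_2$, on which the
unitary group of $\ol B\cap\{p\}'$ acts by right multiplication. Some sequence $v_{s(n)}g_n$, with $g_n$ in
this group, converges in $\|\cdot\|_2$ to an element $z\in\ol B$. Then $z^*z=p$ and $zz^*=p'$.
\end{proof}

\begin{lem}\label{LK1}
Let $B\in\cS$, and let $j:\ol B\to\ol{B\otimes\cZ}$ be induced by $b\mapsto b\otimes1$. Then $j$
factors through $\ol B\to\ol B\otimes Q$, where $Q$ is the universal UHF-algebra, and $j$ is zero
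on $K_1$.
\end{lem}

\begin{proof}
Let $R$ be the II$_1$ factor obtained by completing $\cZ$ with respect to its unique trace
$\tau_\cZ$. The tracial states of $B\otimes\cZ$ are the $\tau\otimes\tau_\cZ$ with $\tau\in T(B)$. So, for
$x\in\ol B$ and $z\in R$, tensoring Cauchy sequences term by term defines
$x\otimes z\in\ol{B\otimes\cZ}$ with $\|x\otimes z\|_2=\|x\|_2\|z\|_2$. This gives a homomorphism
$\ol B\otimes_{\max}R\to\ol{B\otimes\cZ}$, and $j(x)=x\otimes1$. Since $Q$ embeds unitally in $R$, the
first assertion follows.

The second is an Eilenberg swindle. Let $t=(t_n)$ be a sequence of non-negative numbers with
$\sum_nt_n\le1$. Choose mutually orthogonal projections $e_n\in R$ of trace $t_n$. Then
\[
(x_n)\mapsto\sum_nx_n\otimes e_n
\]
is a homomorphism $\ell^\infty(\ol B)\to\ol{B\otimes\cZ}$, since the partial sums are bounded and
$\|\cdot\|_2$-Cauchy. Let $k_t$ be the map that it induces on $K_1$. Any two choices of $(e_n)$ are
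conjugate by a unitary of $R$, so $k_t$ depends only on $t$. Splitting the projections shows that
$k_{t+t'}=k_t+k_{t'}$ whenever the left side is defined.

Let $u$ be a unitary in a matrix algebra over $\ol B$, and let
$y=[(u^2,u^4,u^8,\dots)]\in K_1(\ell^\infty(\ol B))$. Then $2y=[(u^4,u^8,\dots)]$, and so
\[
k_{(0,\frac14,\frac18,\dots)}(y)=k_{(\frac14,\frac18,\dots)}(2y)=k_{(\frac12,\frac14,\frac18,\dots)}(y).
\]
Subtracting, we get
$0=k_{(\frac12,0,0,\dots)}(y)=2k_{(\frac12,0,0,\dots)}([(u,u,\dots)])=j_*[u]$.
\end{proof}

\begin{cor}\label{Ckill}
Let $A,B\in\cS$, and suppose that $A$ satisfies the UCT. There is an endomorphism $\eta$ of $B$ which
induces the identity on $K_*(B)$ and on $T(B)$, and whose extension $\ol\eta:\ol B\to\ol B$ has the
following property: if $x\in KK(A,\ol B)$ is zero on $K_0(A)$, then $\ol\eta_*x=0$.
\end{cor}

\begin{proof}
By Theorem \ref{TZ}, used twice, there is an isomorphism $\mu:B\otimes\cZ\otimes\cZ\to B$ such that
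$\eta(b)=\mu(b\otimes1\otimes1)$ induces the identity on $K$-theory and traces. Then $\ol\eta$ is the
composition
\[
\ol B\stackrel{j}{\to}\ol{B\otimes\cZ}\stackrel{j'}{\to}\ol{B\otimes\cZ\otimes\cZ}\cong\ol B,
\]
where $j$ and $j'$ are as in Lemma \ref{LK1}. By that lemma, $j_*x$ is zero on both $K_0(A)$ and
$K_1(A)$. These groups are countable. So $j_*x$ comes from some $x_0\in KK(A,D)$ which is zero on
$K_*(A)$, where $D\subset\ol{B\otimes\cZ}$ is separable. Since $K_*(D\otimes Q)$ is divisible, the UCT
shows that $x_0$ has image zero in $KK(A,D\otimes Q)$. Finally, $j'|_D$ factors through $D\to D\otimes Q$.
\end{proof}

\section{Existence theorem}

As in \cite{Gar}, we prescribe the class of a lift in an algebra smaller than $B_\infty$, here $E_B$.
This makes the lift equivalent to all of its reindexings.

\begin{thm}\label{Tex}
Let $A,B\in\cS$, and suppose that $A$ satisfies the UCT. Let $\alpha:K_*(A)\to K_*(B)$ and
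$\gamma:T(B)\to T(A)$ be compatible. Then there is a homomorphism $\phi:A\to B$ with
$\phi_*=\alpha$ and $\tau\circ\phi=\gamma(\tau)$ for all $\tau\in T(B)$.
\end{thm}

\begin{proof}
By Lemma \ref{Ldesc}(2), some $\theta_0:A\to\ol B$ induces $\gamma$. By the UCT, some
$\kappa_0\in KK(A,B)$ induces $\alpha$. Compatibility and Lemma \ref{LK0} show that
$[\theta_0]-(q\iota)_*\kappa_0\in KK(A,\ol B)$ is zero on $K_0(A)$. Let $\eta$ be as in
Corollary \ref{Ckill}, and put $\theta=\ol\eta\theta_0$ and $\kappa=\eta_*\kappa_0$. Then $\theta$
induces $\gamma$, $\kappa$ induces $\alpha$, and $[\theta]=q_*\iota_*\kappa$ in $KK(A,\ol B)$.
By Theorem \ref{Tlift}(3), $\theta$ has a lift $\Phi:A\to E_B$ with
\begin{equation}\label{eclass}
[\Phi]=\iota_*\kappa\quad\text{in }KK(A,E_B).
\end{equation}

Let $r$ be a reindexing. Then $r^*\Phi$ also lifts $\theta$. We claim that $[r^*\Phi,\Phi]=0$. Put
\[
P=\{(x,y)\in E_B\oplus E_B:x-y\in J_B\},
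\]
and identify $J_B$ with the ideal $J_B\oplus0$ of $P$. Define homomorphisms $\Delta,\Delta_r:E_B\to P$ by
$\Delta(x)=(x,x)$ and $\Delta_r(x)=(r^*x,x)$. The extension $0\to J_B\to P\to E_B\to0$ is split by
$\Delta$, so $KK(A,J_B)\to KK(A,P)$ is injective. Projection onto the first coordinate shows that
$[\Delta_r\Phi,\Delta\Phi]=[r^*\Phi,\Phi]$ in $KK(A,J_B)$. By \eqref{eclass}, the image of this class in
$KK(A,P)$ is
\[
[\Delta_r\Phi]-[\Delta\Phi]=(\Delta_r\iota)_*\kappa-(\Delta\iota)_*\kappa=0,
\]
because $\Delta_r\iota=\Delta\iota$. This proves the claim.

By Theorem \ref{Tlift}(1), $r^*\Phi\au\Phi$ for every $r$. Lemma \ref{Ldesc}(1) now gives
$\phi:A\to B$ with $\iota\phi=\Ad u\circ s^*\Phi$. This map induces $\gamma$, and
$\iota_*\phi_*=(s^*\iota)_*\alpha=\iota_*\alpha$ as maps into $K_*(B_\infty)$. Finally,
$\iota_*:K_*(B)\to K_*(B_\infty)$ is injective. Indeed, an equivalence between constant projections,
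or an expression of a constant unitary as a product of exponentials, holds approximately in all
far enough coordinates. Therefore $\phi_*=\alpha$.
\end{proof}

\section{Isomorphism theorem}

The next lemma, and its use in Theorem \ref{TS}, adapt Schafhauser's rigidity argument \cite{S3}
to the class $\cS$.

\begin{lem}\label{Linv}
Let $A,B\in\cS$ satisfy the UCT. Let $\phi:A\to B$ be a homomorphism which induces an isomorphism
$\alpha$ on $K$-theory and a homeomorphism $\gamma:T(B)\to T(A)$. Then there is a homomorphism
$\psi:B\to A$, inducing $\alpha^{-1}$ and $\gamma^{-1}$, such that $\psi\phi\au\id_A$.
\end{lem}

\begin{proof}
Here $\iota$ and $q$ refer to the sequence algebras of $A$. By the UCT, $\phi$ is a
$KK$-equivalence. So $\phi^*:KK(B,J_A)\to KK(A,J_A)$ is bijective.

Theorem \ref{Tex} gives $\psi_0:B\to A$ which induces $\gamma^{-1}$. Both $q\iota\psi_0\phi$ and
$q\iota$ induce the identity of $T(A)$. By parts (1) and (3) of Theorem \ref{Ttr}, they are conjugate
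by an exponential, and exponentials lift. Hence a unitary conjugate $\Psi_0:B\to A_\infty$ of
$\iota\psi_0$ satisfies $q\Psi_0\phi=q\iota$. By Theorem \ref{Tlift}(2), there is a lift $\Psi$ of
$q\Psi_0$ with $\phi^*[\Psi,\Psi_0]=[\iota,\Psi_0\phi]$. Then
\begin{equation}\label{einv}
[\Psi\phi,\iota]=[\Psi\phi,\Psi_0\phi]+[\Psi_0\phi,\iota]=0,
\end{equation}
and so $\Psi\phi\au\iota$ by Theorem \ref{Tlift}(1).

Let $r$ be a reindexing. Both $r^*q\Psi$ and $q\Psi$ induce $\gamma^{-1}$, so
$\Ad w\circ r^*q\Psi=q\Psi$ for some unitary $w\in A^\infty$. Composing with $\phi$ shows that $w$
commutes with $q\iota(A)$. By Theorem \ref{Ttr}(3), there is a self-adjoint $h\in A_\infty$ such that
$w=e^{iq(h)}$ and $q(h)$ commutes with $q\iota(A)$. Put $\Psi_t=\Ad e^{ith}\circ r^*\Psi$ for
$t\in[0,1]$. Then $\Psi_1$ is a lift of $q\Psi$, and $(\Psi_t\phi,\Psi\phi)$ is a homotopy of Cuntz
pairs. Using $r^*\iota=\iota$ and \eqref{einv}, we obtain
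\[
\phi^*[\Psi_1,\Psi]=[r^*\Psi\phi,\Psi\phi]=(r^*)_*[\Psi\phi,\iota]+[\iota,\Psi\phi]=0 .
\]
Thus $[\Psi_1,\Psi]=0$, and $r^*\Psi\au\Psi_1\au\Psi$ by Theorem \ref{Tlift}(1).

Lemma \ref{Ldesc}(1) gives $\psi:B\to A$ with $\iota\psi=\Ad u\circ s^*\Psi$. It induces
$\gamma^{-1}$. Since $s^*\Psi\phi\au s^*\iota=\iota$, the maps $\iota\psi\phi$ and $\iota$ are
approximately conjugate by unitaries of $\ell^\infty(\td A)$. Taking far enough coordinates gives
$\psi\phi\au\id_A$. In particular $\psi_*=\alpha^{-1}$.
\end{proof}

\begin{thm}\label{TS}
Let $A,B\in\cS$ satisfy the UCT. Let $\alpha:K_*(A)\to K_*(B)$ be an isomorphism and let
$\gamma:T(B)\to T(A)$ be a compatible affine homeomorphism. Then some isomorphism $A\to B$ induces
$\alpha$ and $\gamma$.
\end{thm}

\begin{proof}
Theorem \ref{Tex} gives $\phi:A\to B$ which induces $\alpha$ and $\gamma$. Lemma \ref{Linv} gives
$\psi$ with $\psi\phi\au\id_A$. Applied to $\psi$, it gives $\chi:A\to B$ with $\chi\psi\au\id_B$. Then
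$\phi\au\chi\psi\phi\au\chi$, so $\phi\psi\au\id_B$. By Elliott's intertwining, $\phi$ is
approximately unitarily equivalent to an isomorphism.
\end{proof}

We now come to the main theorem. Passing to a hereditary subalgebra and recovering the scale at
the end follows Section 14 of \cite{GL}. The difference is that we do so also when there are projections.

\begin{thm}\label{Tmain}
Let $A$ and $B$ be finite separable simple $C^*$-algebras which satisfy the UCT. Suppose that they
are non-elementary and have finite nuclear dimension, or that they are nuclear and $\cZ$-stable.
Then $A\cong B$ if and only if $\Ell(A)\cong\Ell(B)$. Moreover, each isomorphism
$\Ell(A)\to\Ell(B)$ is induced by an isomorphism $A\to B$.
\end{thm}

\begin{proof}
By Theorem \ref{TZ}, $A$ and $B$ are nuclear and $\cZ$-stable under either hypothesis. Only the last
assertion needs proof. Let $(\alpha,\gamma):\Ell(A)\to\Ell(B)$ be an isomorphism.

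Fix a non-zero $c\in\Ped(A)_+$. By Theorem \ref{Treg}(3) there are $a_0\in(A\otimes\cK)_+$ and
$b_0\in(B\otimes\cK)_+$, neither Cuntz equivalent to a projection, such that
\[
d_\tau(a_0)=\tau(c)\ \text{ for }\tau\in\td T(A)\qquad\text{and}\qquad
d_\tau(b_0)=\gamma(\tau)(c)\ \text{ for }\tau\in\td T(B).
\]
Put $A_0=\Her(a_0)$ and $B_0=\Her(b_0)$. These algebras are non-unital, satisfy the UCT and have
only bounded traces. The set $T(A_0)$ is identified with the compact base $\{\tau:\tau(c)=1\}$, and
$T(B_0)$ with its preimage under $\gamma$. So $A_0,B_0\in\cS$. By Theorem \ref{TS}, an isomorphism
$\phi_0:A_0\to B_0$ induces $(\alpha,\gamma)$ under the identifications of Definition \ref{DEll}.

Regard $A$ and $A_0\otimes\cK$ as hereditary subalgebras of $A\otimes\cK\otimes\cK$, and do the same
for $B$. Take $e_A=1_A$ if $A$ is unital, and likewise for $B$. A strictly positive element $e$ of
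$A_0\otimes\cK$ has $d_\tau(e)=\infty$ for all $\tau\ne0$. By Theorem \ref{Treg}(2),
$(e_A-\ep)_+\lesssim e$ for all $\ep>0$, and so $e_A\lesssim e$. Theorem \ref{Treg}(4) gives an
isomorphism $\Ad v$ of $A$ onto a hereditary subalgebra of $A_0\otimes\cK$. Put
$\Lambda=(\phi_0\otimes\id_\cK)\circ\Ad v$ and $b=\Lambda(e_A)$. Then $\Lambda$ is an isomorphism of
$A$ onto $\Her(b)\subset B\otimes\cK\otimes\cK$ which induces $(\alpha,\gamma)$, and
\begin{equation}\label{erank}
d_\tau(b)=\Sigma_A(\gamma(\tau))=\Sigma_B(\tau)=d_\tau(e_B)\quad\text{for all }\tau\in\td T(B).
\end{equation}

We claim that $b$ and $e_B$ are Cuntz equivalent. If a projection $p\in A$ satisfies
$\rho_A([p])=\Sigma_A$, then every trace vanishes on $(1-p)A(1-p)$, so $p$ is the unit of $A$. The same
holds for $B$. Hence $A$ is unital if and only if $B$ is, and in that case $\alpha([1_A])=[1_B]$. In the
unital case, $b$ and $e_B$ are therefore projections with the same class in $K_0(B)$, and they are
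equivalent by stable rank one. In the non-unital case, $\Her(b)$ and $\Her(e_B)$ have no unit. By
Theorem \ref{Treg}(4), neither $b$ nor $e_B$ is then Cuntz equivalent to a projection, and the claim
follows from \eqref{erank} and Theorem \ref{Treg}(3).

Theorem \ref{Treg}(4) now gives an isomorphism $\Ad v':\Her(b)\to\Her(e_B)=B$. By the remark
following that theorem, $\Ad v'\circ\Lambda:A\to B$ induces $(\alpha,\gamma)$.
\end{proof}

\begin{rem}
The word ``non-elementary'' does not appear in the statement of Theorem 14.9 of \cite{GL}, but it has
to be understood there: $\C$ and $\cZ$ both have finite nuclear dimension, and their Elliott invariants
agree. The version for amenable $\cZ$-stable algebras, stated in the abstract and the introduction of
\cite{GL}, is the second alternative of Theorem \ref{Tmain}.
\end{rem}

\begin{thebibliography}{99}\small

\bibitem{Bl} B. Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge Univ. Press, 1998.

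\bibitem{BG} B. Bouwen and J. Gabe, \emph{A unified approach for classifying simple nuclear $C^*$-algebras}, arXiv:2412.15968.

\bibitem{Br} L. G. Brown, \emph{Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. 71 (1977), 335--348.

\bibitem{CCEGSTW} J. Carri\'on, J. Castillejos, S. Evington, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Tracially complete $C^*$-algebras}, arXiv:2310.20594.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{CETW} J. Castillejos, S. Evington, A. Tikuisis and S. White, \emph{Classifying maps into uniform tracial sequence algebras}, M\"unster J. Math. 14 (2021), 265--281, with an erratum. Statements are quoted from arXiv:2006.04485.

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. 224 (2021), 245--290.

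\bibitem{CEI} K. T. Coward, G. A. Elliott and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for $C^*$-algebras}, J. Reine Angew. Math. 623 (2008), 161--193.

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in $KK$-theory}, $K$-Theory 23 (2001), 305--322.

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable $C^*$-algebras with finite decomposition rank, II}, arXiv:1507.03437.

\bibitem{EGLN1} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{Simple stably projectionless $C^*$-algebras with generalized tracial rank one}, arXiv:1711.01240.

\bibitem{EGLN2} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{The classification of simple separable $KK$-contractible $C^*$-algebras with finite nuclear dimension}, arXiv:1712.09463.

\bibitem{EK} G. A. Elliott and D. Kucerovsky, \emph{An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math. 198 (2001), 385--409.

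\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. 133 (2011), 969--1005.

\bibitem{FLL} X. Fu, K. Li and H. Lin, \emph{Tracial approximate divisibility and stable rank one}, J. London Math. Soc. 106 (2022), 3008--3042.

\bibitem{Ga1} J. Gabe, \emph{A note on nonunital absorbing extensions}, Pacific J. Math. 284 (2016), 383--393.

\bibitem{Ga2} J. Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. 761 (2020), 247--289.

\bibitem{GM} J. Gabe and A. Miller, \emph{$K_1^\Delta$ for $C^*$-algebras}, arXiv:2610.06187.

\bibitem{Gar} E. Gardella, \emph{A classification theorem for amenable, strongly outer actions}, arXiv:2612.11494.

\bibitem{GL2} G. Gong and H. Lin, \emph{On classification of simple non-unital amenable $C^*$-algebras, II}, arXiv:1702.01073.

\bibitem{GL3} G. Gong and H. Lin, \emph{On classification of non-unital amenable simple $C^*$-algebras, III, the range and the reduction}, arXiv:2010.01788.

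\bibitem{GL} G. Gong and H. Lin, \emph{On classification of nonunital amenable simple $C^*$-algebras, IV: Stably projectionless $C^*$-algebras}, Ann. $K$-Theory 9 (2024), 143--339. Numbering follows the December 2021 preprint, whose title has III in place of IV.

\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\cZ$-stable $C^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020), 63--450 and 451--539.

\bibitem{HR} J. Hjelmborg and M. R{\o}rdam, \emph{On stability of $C^*$-algebras}, J. Funct. Anal. 155 (1998), 153--170.

\bibitem{JT} K. K. Jensen and K. Thomsen, \emph{Elements of $KK$-theory}, Birkh\"auser, 1991.

\bibitem{Lin} H. Lin, \emph{Stable approximate unitary equivalence of homomorphisms}, J. Operator Theory 47 (2002), 343--378.

\bibitem{Oz} N. Ozawa, \emph{Dixmier approximation and symmetric amenability for $C^*$-algebras}, J. Math. Sci. Univ. Tokyo 20 (2013), 349--374.

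\bibitem{Rbk} M. R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002, 1--145.

\bibitem{R} M. R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004), 1065--1084.

\bibitem{RS} J. Rosenberg and C. Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. 55 (1987), 431--474.

\bibitem{S1} C. Schafhauser, \emph{A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. 759 (2020), 291--304.

\bibitem{S2} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020), 309--352.

\bibitem{S3} C. Schafhauser, \emph{$KK$-rigidity of simple nuclear $C^*$-algebras}, arXiv:2408.02745.

\bibitem{Sk} G. Skandalis, \emph{Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J. Cuntz)}, $K$-Theory 1 (1988), 549--573.

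\bibitem{Sz} G. Szab\'o, \emph{The uniqueness theorem for Kasparov theory}, arXiv:2601.23029.

\bibitem{Ti} A. Tikuisis, \emph{Nuclear dimension, $\cZ$-stability, and algebraic simplicity for stably projectionless $C^*$-algebras}, Math. Ann. 358 (2014), 729--778.

\bibitem{TT} A. Tikuisis and A. Toms, \emph{On the structure of Cuntz semigroups in (possibly) nonunital $C^*$-algebras}, Canad. Math. Bull. 58 (2015), 402--414.

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017), 229--284.

\bibitem{TW} A. Toms and W. Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007), 3999--4029.

\bibitem{W} W. Winter, \emph{Nuclear dimension and $\cZ$-stability of pure $C^*$-algebras}, Invent. Math. 187 (2012), 259--342.

\end{thebibliography}
\end{document}
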